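# Complete Fairness for Multiparty Boolean Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which Boolean functions a fixed number of parties can compute with full security, and in particular with complete fairness, when a majority of them may be corrupted. Characterizations were previously known when at most half of the parties are corrupted. Assuming enhanced trapdoor permutations and a broadcast channel, we give a necessary and sufficient condition for every finite function with a common one-bit output, deterministic or randomized, and every family of corruptible coalitions. The condition concerns the faces of certain polytopes, and can be checked by linear programming. Our protocol repeats a cryptographic implementation of a single finite extensive-form game, so that fairness can be analyzed exactly in that game. As applications, we show that every monotone function can be computed against any number of corruptions, and that the same holds for almost every function on large domains of equal size if and only if the number of parties is odd.

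## 1 Introduction

A protocol is *completely fair* if no coalition can learn the output while withholding it from the other parties. With an honest majority, every function can be computed in this way [14]. Without one, Cleve [9] showed that even the XOR of two bits cannot. Gordon, Hazay, Katz, and Lindell [15] discovered that some nontrivial functions nevertheless can, which raised the question of exactly which ones. Building on [3, 5, 22], Asharov, Beimel, Makriyannis, and Omri [4] (ABMO) answered it for two-party Boolean functions with a common output. They extended the answer to a constant number of parties, at most half of whom are corrupted.

Much less is known when the corrupted parties form a strict majority. Gordon and Katz [16], who began the study of this case, gave protocols for the OR of $n$ bits and the majority of three bits. Dachman-Soled [11] handled $n$-party majority with $n/2+O(1)$ corruptions. The characterization problem is stated as open in [7], and to our knowledge it has remained open even for Boolean functions of three parties.

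Consider the following three-party function $g$. Parties 1 and 3 each hold a bit. Party 2 can either veto, making the output 0, or abstain, making the output $x_1\oplus x_3$. Let $g'$ be the same function, except that party 2 has a third input that makes the output 1. If we merge the parties into two groups, both functions become fair two-party functions, because the group containing party 2 can force the output 0. On the other hand, both become XOR when party 2 abstains. As we shall see, $g'$ can be computed against two corruptions and $g$ cannot. So neither the two-party partitions of a function nor its two-party restrictions settle the matter.

Designing protocols also becomes harder. After one party aborts, several remain, and they must agree on an output that respects their inputs. Every possible set of survivors therefore needs a backup. A coalition sees the backups of all its subsets, and it can abort repeatedly, learning more each time.

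**Our contributions.** In Section 3.1, we define what it means for a function to be *determined* with respect to a family of possible honest sets. Our main theorem says that a Boolean function can be computed with full security if and only if it is determined. Section 3.2 applies the definition to $g$ and $g'$.

In Section 3.3, we prove necessity. We use Cleve's backup values, with signed weights on the inputs as in the work of Makriyannis [22] and Daza and Makriyannis [12] (see also [1]). The additional ingredient is that corrupted parties who follow the protocol confine the simulator to a face of the polytope of ideal attacks. Polytopes of this kind were used in the two-party case by Asharov [3].

In Section 4, we prove sufficiency. Our analysis parallels the idea of Halpern, Pass, and Seeman [18] that a cryptographic protocol can *represent* one finite game. What cryptography hides is modeled by the information sets of that game, and every efficient deviation is mirrored by strategies in it. They use this idea to transfer equilibria. We consider coalitions, and transfer a perfect simulator.

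Several features of our game come from earlier protocols: hiding the decisive round among decoys [15, 19], using input-independent backups just before that round [4], sharing backups among sets of survivors [6, 16], and restarting after a cheater is identified [10, 14]. The main new step is the joint distribution of the backups. We first construct it as a signed measure, by prescribing its moments, and then make it positive by induction on the set of survivors.

In Section 5, we apply the characterization to monotone functions and to random functions.

## 2 Preliminaries

### 2.1 Full security

Let $N=\{1,\dots,n\}$ be the set of parties. Party $i$ has a finite input set $X_i$. For $S\subseteq N$, let $X_S=\prod_{i\in S}X_i$; we call its elements *assignments* to $S$. A *Boolean function* is a map $f:X_N\to[0,1]\cap\mathbb Q$, where $f(x)$ is the probability that the common output is 1. We write $f^1=f$ and $f^0=1-f$. Both $n$ and $f$ are fixed as the security parameter $\kappa$ grows.

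Let $\mathcal H$ be a family of nonempty subsets of $N$ that contains $N$ and is closed under supersets. Its members are the possible sets of honest parties. Tolerating $t<n$ corruptions corresponds to $\mathcal H=\{H:|H|\ge n-t\}$. Whenever $H$ is given, $T$ denotes $N\setminus H$.

The parties run in polynomial time and communicate in synchronous rounds over secure channels and a broadcast channel. The adversary corrupts $T$ at the start and may deviate arbitrarily. It is *rushing*: in each round, it receives the honest parties' messages before sending its own.

In an *ideal execution*, a simulator controlling $T$ sends one $z\in X_T$ to a trusted party. The trusted party draws a bit that is 1 with probability $f(x_H,z)$ and gives it to everyone. The honest parties output this bit.

**Definition 2.1.** A protocol computes $f$ with *$\mathcal H$-full security* if, for every $H\in\mathcal H$ and every probabilistic polynomial-time (PPT) adversary controlling $T$, there is a PPT simulator such that the joint outputs of the adversary and the honest parties are computationally indistinguishable from those of the simulator and the honest parties in the ideal execution. As usual, the negligible bound is uniform over inputs and auxiliary inputs.

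### 2.2 Cryptographic tools

In an ideal execution with *identifiable abort*, the adversary receives its outputs first. It then either lets the honest parties receive theirs, or names a corrupted party, whose name they receive instead. We use the following standard results.

**Theorem 2.2** ([13, 14]; see [10, 20] for identifiable abort). *If enhanced trapdoor permutations exist, then existentially unforgeable signature schemes exist, and every polynomial-time randomized functionality can be computed securely with identifiable abort, in the model above, against any number of corruptions.*

We also use sequential composition [8]: a protocol that makes sequential calls to ideal functionalities remains secure when the calls are replaced by secure protocols.

### 2.3 Signed measures

Let $\mu$ be a signed measure on a finite partially ordered set. Its *moment* at $\psi$ is $\mu[\psi]=\mu(\{\varphi:\varphi\ge\psi\})$. We write $\delta_a$ for the point mass at $a$.

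**Lemma 2.3.** *Every real function on a finite partially ordered set is the moment function of exactly one signed measure. If the moments vanish on an upward-closed set, then the measure vanishes at every point of that set.*

*Proof.* Use downward induction on $\mu(\{\psi\})=\mu[\psi]-\sum_{\varphi>\psi}\mu(\{\varphi\})$. ∎

## 3 Determined Functions

### 3.1 Definitions

For an assignment $x_S$, let $p^c(x_S)$ be the average of $f^c$ over all extensions of $x_S$ to $N$. The bit $c$ is *possible* for $x_S$ if $p^c(x_S)>0$. A bit that is possible for an assignment is possible for all its restrictions.

Fix a nonempty set $H$. Each $z\in X_T$ gives a vector $v_z=f(\cdot,z)\in[0,1]^{X_H}$. The polytope
$$P_H=\operatorname{conv}\{v_z:z\in X_T\}$$
describes all the effects that a simulator can have on the honest output.

Let $y$ be an assignment to a subset of $T$. Define $F(H,y)$ to be the smallest face of $P_H$, possibly $P_H$ itself, that contains $v_z$ for all $z$ extending $y$. Equivalently, it is the face whose relative interior contains the average $p^1(\cdot,y)$. Let
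$$K(H,y)=\{c\in\{0,1\}:\text{the constant vector }c\text{ lies in the affine hull of }F(H,y)\}.$$
Intuitively, $c\in K(H,y)$ says that the output $c$ can be forced on $H$ by a mixture of inputs from this face, if negative weights are allowed.

**Definition 3.1.** The function $f$ is *$\mathcal H$-determined* if, for every ordered pair of disjoint sets $H,H'\in\mathcal H$ and every assignment $y$ to $N\setminus(H\cup H')$,
$$0\in K(H,y)\quad\text{or}\quad 1\in K(H',y).$$

The name comes from win–lose games, which are determined if one side can force 0 or the other can force 1. For fixed $n$, the condition can be checked by linear programming, in time polynomial in the size of the table of $f$. We can now state our main result.

**Theorem 3.2.** *If $f$ can be computed with $\mathcal H$-full security, then $f$ is $\mathcal H$-determined. If enhanced trapdoor permutations exist, then the converse also holds.*

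With an honest majority, the condition is vacuous. With exactly $n/2$ corruptions, it involves only partitions into two halves, which is the case treated by ABMO.

We will need four properties of $K$.

**Lemma 3.3.**

- **K1.** *If $y'$ extends $y$, then $F(H,y')\subseteq F(H,y)$ and $K(H,y')\subseteq K(H,y)$.*
- **K2.** *If $\emptyset\ne H'\subseteq H$ and $y'$ extends $y$ by an assignment to $H\setminus H'$, then $K(H,y)\subseteq K(H',y')$.*
- **K3.** *If $c\in K(H,y)$, then $c$ is possible for $(x_H,y)$, for every $x_H$.*
- **K4.** *If $1-c$ is impossible for some $z\in X_T$ extending $y$, then $c\in K(H,y)$.*

*Proof.* K1 is immediate.

For K2, fixing the inputs of $H\setminus H'$ defines a linear map from $P_H$ into $P_{H'}$. It preserves constant vectors and sends $p^1(\cdot,y)$ to $p^1(\cdot,y')$. The preimage of $F(H',y')$ is a face of $P_H$ containing $p^1(\cdot,y)$, so it contains $F(H,y)$. The claim follows by taking affine hulls.

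For K3, suppose that $c$ is impossible for $(x_H,y)$. The points of $P_H$ whose $x_H$-coordinate is $1-c$ form a face containing $p^1(\cdot,y)$. Hence that coordinate equals $1-c$ on the affine hull of $F(H,y)$.

For K4, note that $v_z$ is the constant vector $c$. ∎

### 3.2 The veto example

Take $H=\{1\}$ and $H'=\{3\}$, and let $y$ say that party 2 abstains. For $g$, the polytope $P_H$ is the triangle with vertices $(0,0)$, $(0,1)$, and $(1,0)$. The face $F(H,y)$ is the edge joining $(0,1)$ and $(1,0)$, whose affine hull contains neither $(0,0)$ nor $(1,1)$. The same holds for $H'$, so $g$ is not determined for two corruptions.

For $g'$, the polytope is the whole square, and the same segment is a diagonal. The face is therefore the square, and $K(H,y)=K(H',y)=\{0,1\}$. The remaining cases follow from K4. If $y$ says that party 2 forces $c$, then $c$ belongs to both $K(H,y)$ and $K(H',y)$. If party 2 belongs to one of the two honest sets, then $K$ contains both bits for the other. Thus $g'$ is determined.

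### 3.3 Necessity

**Theorem 3.4.** *If $f$ can be computed with $\mathcal H$-full security, then $f$ is $\mathcal H$-determined.*

*Proof.* Suppose that an $r(\kappa)$-round protocol is fully secure, but $0\notin K(H,y)$ and $1\notin K(H',y)$ for some $H,H',y$ as in Definition 3.1. Write $F=F(H,y)$ and $F'=F(H',y)$. There are vectors $\lambda$ and $\lambda'$ such that
$$\langle\lambda,v\rangle=1\quad(v\in F),\qquad \langle\lambda',\mathbf 1-v\rangle=1\quad(v\in F').$$
Let $\sigma=\langle\lambda',\mathbf 1\rangle$, so that $\langle\lambda',v\rangle=\sigma-1$ on $F'$.

Fix inputs $a\in X_H$, $b\in X_{H'}$, and $y$, and choose all the random tapes. Let $A_t$ be the output of the first party of $H$ if $H'$ falls silent after round $t$ and there is no other deviation. Define $B_t$ in the same way with $H$ and $H'$ exchanged. The coalition $N\setminus H$ can compute $B_t$ once it has received the round-$t$ messages of $H$, and symmetrically for $A_t$. We write $\approx$ for equality up to a negligible function. The bounds below are uniform in $t$, since $t$ can be supplied as auxiliary input.

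The *profile* of an adversary controlling $N\setminus H$, with inputs $(b,y)$, is the vector whose $a$-coordinate is the probability that the first party of $H$ outputs 1. By security, every profile is negligibly close to $P_H$. The profile $(\mathbb E A_t)_a$ can be produced by corrupting only $H'$. It is therefore negligibly close to $\operatorname{conv}\{f(\cdot,b',y):b'\in X_{H'}\}\subseteq F$.

We use the following observation: *if the average of two profiles is negligibly close to $F$, then so is each of them.* To see this, take an affine function that is nonnegative on $P_H$ and vanishes there exactly on $F$. Its value on each of the two profiles must be negligible. Each is thus negligibly close to a mixture of the $v_z$ that has negligible weight outside $F$.

Consider the adversary controlling $N\setminus H$ that computes $B_t$ by rushing. It silences $H'$ after round $t$ if $B_t=1$, and after round $t-1$ otherwise. The other corrupted parties follow the protocol. Its profile is $\mathbb E[A_{t-1}+B_t(A_t-A_{t-1})]$. Adding the profile of the adversary that uses the opposite rule gives $\mathbb EA_{t-1}+\mathbb EA_t$. By the observation, for every $b$,
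$$\sum_a\lambda(a)\,\mathbb E[B_t(A_t-A_{t-1})]\approx0.$$
Exchanging the roles, and using $A_{t-1}$ to make the decision, we get for every $a$
$$\sum_b\lambda'(b)\,\mathbb E[A_{t-1}(B_t-B_{t-1})]\approx0.$$
Let $C_t=\sum_{a,b}\lambda(a)\lambda'(b)\,\mathbb E[A_tB_t]$. The two displays give $C_t\approx C_{t-1}$, so $C_r\approx C_0$. By correctness,
$$C_r\approx\sum_{a,b}\lambda(a)\lambda'(b)f(a,b,y)=\sigma .$$

It remains to compute $C_0$. The bits $A_0$ and $B_0$ need not be independent, since both depend on the tapes of the parties outside $H\cup H'$. However, the coalition $N\setminus H$ can compute $B_0$ before the protocol starts. Let it keep its tapes if $B_0=1$, resample them once otherwise, and silence $H'$ from the start. Its profile is $\mathbb E[A_0B_0]+(1-\mathbb EB_0)\,\mathbb EA_0$. Adding the profile for the opposite rule gives $2\,\mathbb EA_0$.

Since $\mathbb EB_0$ does not depend on $a$, the observation yields $\sum_a\lambda(a)\mathbb E[A_0B_0]\approx\mathbb EB_0$. Hence $C_0\approx\sum_b\lambda'(b)\,\mathbb EB_0\approx\sigma-1$, a contradiction. ∎

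## 4 An Underlying Game for Determined Functions

Throughout this section, $f$ is $\mathcal H$-determined. We construct a finite game in which a dealer, who knows the inputs, fills a system of nested envelopes. The game may end without an output, but in that case the coalition has learned nothing, so it can safely be played again. We then replace the dealer and the envelopes by cryptography.

### 4.1 The game

For $S\in\mathcal H$, define a finite tree $\mathcal T_S$ recursively. Its root is *owned* by $S$. For each $r\in\{1,2\}$ and each $S'\in\mathcal H$ with $S'\subsetneq S$, the root has a child $(r,S')$, which is the root of a copy of $\mathcal T_{S'}$. We call these copies the *first-step* and *second-step* subtrees, according to $r$. Let $O(\nu)$ be the owner of node $\nu$. We call $\nu$ a *$T$-node* if $O(\nu)\subseteq T$.

Fix $H\in\mathcal H$ with $H\subseteq S$. In the game $G_S$, the dealer secretly gives each node of $\mathcal T_S$ a label in $\{0,1,\bot\}$. Play starts at the root. At a node $\nu$, it proceeds as follows.

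- **Steps $r=1,2$.** The coalition $T$ sees all labels in the subtrees of the children $(r,S')$ of $\nu$ with $S'\subseteq T$. It then either completes the step or makes a party in $O(\nu)\cap T$ abort. If the step is completed, every child $(r,S')$ of $\nu$ becomes the *fallback* of its owner $S'$, replacing any earlier fallback.
- **Step 3.** The node $\nu$ is *opened*, and $T$ sees its label. If the label is a bit, the game ends with that outcome. Otherwise $T$ either completes the step, ending the game with outcome $\bot$, or makes a party in $O(\nu)\cap T$ abort.

When party $i$ aborts, play moves to the fallback of $O(\nu)\setminus\{i\}$. This set contains $H$, so it belongs to $\mathcal H$. It lacks a fallback only if the abort occurs in step 1 at the root. In that case the game ends *early*, with outcome $\bot$.

A terminal history $h$ records what $T$ saw and did. Let $E_h$ be the set of labelings that agree with what it saw. For each pure strategy $s$ of $T$, the sets $E_h$ with $h$ consistent with $s$ partition the labelings.

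The coalition sees only $T$-nodes and opened nodes. Once a node has been opened, all further play takes place in its second-step subtrees. Thus the opened nodes form a descending chain, their owners contain $H$, and all except possibly the last are labeled $\bot$.

Fix $x_T$. If $h$ ends with a bit at node $\nu$, let
$$y_h=x_{O(\nu)\setminus H},\qquad F_h=F(H,y_h),\qquad K_h=K(H,y_h).$$
We call $h$ *direct* if it ends with a bit at the root.

### 4.2 A dealer with signed probabilities

Fix $S\in\mathcal H$ and $x_S$. Let the *forest* be $\mathcal T_S$ without its root. A labeling of the tree or of the forest is *closed* if, whenever a node is labeled by a bit, all its descendants have the same label. It is *admissible* if every bit label, at a node $\nu$, is possible for $x_{O(\nu)}$.

Order the closed labelings of the forest by letting $\psi\le\varphi$ if $\varphi$ agrees with $\psi$ wherever $\psi$ has a bit. The least element is the *blank* labeling, in which all labels are $\bot$. The inadmissible labelings form an upward-closed set.

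For a bit $w$, let $Q_w$ be the following distribution on closed labelings of the forest. Choose a uniform bit $j$, label all first-step subtrees $j$ throughout, and label all second-step subtrees $w$ throughout. This is a simple way to deliver the output $w$, but an abort may then produce a bit that the coalition has no right to force. We cancel these events with a correction that does not depend on $w$.

Let $\psi$ be a closed labeling of the forest. Its *top nodes* are the bit-labeled nodes with no bit-labeled proper ancestor. Denote them by $\nu_1,\dots,\nu_k$, with owners $S_i$ and labels $c_i$, and put
$$H_i=S_i\setminus\bigcup_{j\ne i}S_j .$$
Call $\nu_i$ *critical* if

- $c_i$ is impossible for $x_{S_i}$, or
- $H_i\in\mathcal H$ and $c_i\notin K(H_i,x_{S_i\setminus H_i})$.

When $H_i\in\mathcal H$, the first alternative implies the second, by K3. The next lemma is the only place in the construction where we use the assumption that $f$ is determined.

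**Lemma 4.1.** *All critical nodes of $\psi$ have the same label.*

*Proof.* Suppose that $\nu_i$ and $\nu_j$ are critical, with $c_i=0$ and $c_j=1$. Note that $H_i\cap S_j=H_j\cap S_i=\emptyset$.

If both $H_i$ and $H_j$ are in $\mathcal H$, extend $x_{S\setminus(H_i\cup H_j)}$ to an assignment $y$ to $N\setminus(H_i\cup H_j)$. By K1, $0\notin K(H_i,y)$ and $1\notin K(H_j,y)$, contradicting Definition 3.1.

If only $H_j$ is in $\mathcal H$, then 0 is impossible for $x_{S_i}$, and hence for every extension of $x_{S\setminus H_j}$ to $N\setminus H_j$. By K4, $1\in K(H_j,x_{S_j\setminus H_j})$, so $\nu_j$ is not critical. The case where only $H_i$ is in $\mathcal H$ is symmetric.

If neither is in $\mathcal H$, then both bits are impossible for $x_S$, which cannot happen. ∎

Define $\theta(\psi)=1-c$ if $\psi$ has a critical node labeled $c$, and $\theta(\psi)=0$ if it has no critical node.

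**Lemma 4.2.**

*(a) If $\psi$ is inadmissible, then $\theta(\psi)$ is the only bit possible for $x_S$.*

*(b) Let $H\in\mathcal H$ and $H\subseteq S$. Suppose that all top nodes of $\psi$ are $T$-nodes, except possibly one, $\nu_1$, whose owner contains $H$. Then $\theta(\psi)$ does not depend on $x_H$. If the exceptional node exists and $c_1\notin K(H,x_{S_1\setminus H})$, then $\theta(\psi)=1-c_1$.*

*Proof.* (a) If some node has an impossible label $c$, then so does the top node at or above it. That node is critical, and $c$ is impossible for $x_S$.

(b) Whether a $T$-node is critical depends only on $x_T$. For the exceptional node we have $H\subseteq H_1$, so $H_1\in\mathcal H$. Whether it is critical therefore depends only on $x_{S_1\setminus H_1}$, which is part of $x_T$. Finally, $K(H_1,x_{S_1\setminus H_1})\subseteq K(H,x_{S_1\setminus H})$ by K2, which gives the last claim. ∎

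By Lemma 2.3, there is a signed measure $Z$ on closed labelings of the forest that has total mass 0 and satisfies
$$Z[\psi]=-Q_{\theta(\psi)}[\psi]\qquad\text{for every nonblank }\psi .$$
Let $\mu_w=Q_w+Z$. Then $\mu_w$ has total mass 1, and
$$\mu_w[\psi]=0\quad\text{if }\psi\text{ is nonblank and }\theta(\psi)=w.\tag{1}$$

We next add the root. Let $R_w$ be defined like $Q_w$, except that the subtree $(1,S')$ is labeled $1-j$ when $j$ is impossible for $x_{S'}$. Writing the root label first, define
$$M_w=\delta_w\otimes R_w+\delta_\bot\otimes(\mu_w-R_w),\qquad M=p^0(x_S)M_0+p^1(x_S)M_1 .$$
These signed measures have total mass 1. Moreover,
$$\text{if }w\text{ is possible for }x_S,\text{ then }R_w\text{ and }\mu_w\text{ are supported on closed admissible labelings.}\tag{2}$$
For $R_w$ this holds by construction. For $\mu_w$ it follows from (1), Lemma 4.2(a), and Lemma 2.3.

**Lemma 4.3.** *Fix $H\in\mathcal H$ with $H\subseteq S$, an assignment $x_T$, and a terminal history $h$ of $G_S$. Let $e_w(h)=M_w(E_h)$.*

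*(a) Neither $e_0(h)$ nor $e_1(h)$ depends on $x_H$.*

*(b) If $h$ has outcome $\bot$ and both bits are possible for $x_{S\setminus H}$, then $e_0(h)=e_1(h)$.*

*(c) If $h$ has a bit outcome $c$, and either $h$ is direct or $c\notin K_h$, then $e_{1-c}(h)=0$.*

*Proof.* Let $E$ be the event that the forest agrees with the labels seen in $h$. We first establish three facts about $\mu_w(E)$.

In the indicator of $E$, replace each factor $\mathbf 1[\varphi_\nu=\bot]$ by $1-\mathbf 1[\varphi_\nu=0]-\mathbf 1[\varphi_\nu=1]$, and expand. On closed labelings, each resulting product is either zero or, up to sign, the indicator of $\{\varphi\ge\psi\}$, where $\psi$ is obtained by propagating the prescribed bits downward. The top nodes of $\psi$ are $T$-nodes or opened nodes. At most one of them is opened, since the opened nodes form a chain. Thus Lemma 4.2(b) applies to every term, and we get the first fact.

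(i) The number $\mu_w(E)$ does not depend on $x_H$.

Suppose next that $h$ ends with a bit $c\notin K_h$ at a node $\nu$ of the forest. Every $\psi$ in the expansion labels $\nu$ by $c$. The top node $\nu_1$ at or above $\nu$ also has label $c$, and its owner contains $O(\nu)$. By K1, $c\notin K(H,x_{O(\nu_1)\setminus H})$, so $\theta(\psi)=1-c$. Now (1) gives the second fact.

(ii) If $h$ ends in the forest with a bit $c\notin K_h$, then $\mu_{1-c}(E)=0$.

The distributions $Q_0$ and $Q_1$ never use the label $\bot$, and they agree on the first-step subtrees. This gives the third fact.

(iii) If $h$ ends early, or ends in the forest with $\bot$, then $\mu_0(E)=\mu_1(E)$.

There are now three cases. If the root is not opened, then $e_w(h)=\mu_w(E)$, and (i)–(iii) prove the lemma.

In the other two cases, the root is opened. Then $E$ involves a first-step subtree $(1,S')$ only if $S'\subseteq T$, so $R_w(E)$ does not depend on $x_H$. If the root label is a bit $c$, then $e_c(h)=R_c(E)$ and $e_{1-c}(h)=0$, as required.

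If the root label is $\bot$, then $e_w(h)=\mu_w(E)-R_w(E)$, which proves (a). If play continues, it ends in a second-step subtree, so $R_w(E)=0$ unless the outcome is $w$. Then (b) and (c) follow from (iii) and (ii). If play ends at the root, the outcome is $\bot$. Under the hypothesis of (b), we then have $R_w(E)=Q_w(E)$, so $e_w(h)=Z(E)$ for both values of $w$. ∎

### 4.3 A dealer with true probabilities

We now say exactly what a simulator needs. Fix $H$, $x_T$, and a pure strategy $s$ of $T$ in $G_S$. Let $\Omega_o$ be the set of terminal histories that are consistent with $s$ and have outcome $o$.

**Definition 4.4.** Let $W$ be a signed measure on labelings, depending on $x_S$. A *certificate* for $W$ consists of rational numbers $u(h)$ for $h\in\Omega_\bot$, and $q(h,z)$ for $h\in\Omega_0\cup\Omega_1$ and $z\in X_T$, such that the following conditions hold.

- **C1.** For every $x_H$, we have $W(E_h)=u(h)$ if $h\in\Omega_\bot$, and $W(E_h)=\sum_zq(h,z)f^c(x_H,z)$ if $h\in\Omega_c$ for a bit $c$.
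- **C2.** If both bits are possible for $z$, then $\sum_{h\in\Omega_0}q(h,z)=\sum_{h\in\Omega_1}q(h,z)$.

If $W$ is a probability distribution, a nonnegative certificate gives a perfect simulator. Let $\pi(z)=\sum_{h\in\Omega_c}q(h,z)$, where $c$ is any bit possible for $z$. This is well defined by C2, and summing C1 over $h$ gives $\sum_hu(h)+\sum_z\pi(z)=1$.

With probability $u(h)$, the simulator returns $h\in\Omega_\bot$ without calling the trusted party. With probability $\pi(z)$, it sends $z$, receives a bit $c$, and returns $h\in\Omega_c$ with probability $q(h,z)/\pi(z)$. By C1, the history has exactly the right distribution. Its outcome is the trusted party's answer if a call was made, and $\bot$ otherwise.

To absorb negative entries in the induction, we need certain entries to be strictly positive. A labeling of $\mathcal T_S$ is *plausible* if it is closed and every bit label, at a node $\nu$, is possible for $x_{O(\nu)\setminus H}$. A history $h$ is *plausible* if $E_h$ contains a plausible labeling. The *essential* entries of a certificate are the $u(h)$ with $h$ plausible, and the $q(h,z)$ with $h$ plausible and $v_z\in F_h$. A certificate is *strict* if it is nonnegative and all its essential entries are positive.

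**Lemma 4.5.** *Suppose that $h\in\Omega_c$ is plausible and not direct, where $c$ is a bit, and that $1-c$ is possible for $y_h$. Then there is an $h'\in\Omega_{1-c}$ that is plausible and not direct, with $F_{h'}\supseteq F_h$.*

*Proof.* Let $\varphi\in E_h$ be plausible, and consider the moment when play arrives at the final node $\nu$ of $h$. Define $\varphi'$ as follows. On the subtrees that $T$ has seen so far, copy $\varphi$. Give the label $1-c$ to the subtree of $\nu$, and to the subtrees of the current fallbacks of all $S'$ with $H\subseteq S'\subsetneq O(\nu)$. Label everything else $\bot$.

These subtrees are rooted at distinct, previously unvisited children of visited nodes. The set of visited nodes is closed under ancestors, so the subtrees are disjoint and contain no previously visited node. Hence $\varphi'$ is well defined and plausible.

Under $\varphi'$ and $s$, play reaches $\nu$ as before. From then on, it visits only nodes labeled $1-c$ whose owners lie in $O(\nu)$. Let $h'$ be the resulting history. By K1, $F_{h'}\supseteq F_h$. ∎

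**Theorem 4.6.** *For every $S\in\mathcal H$, there are $\varepsilon_S>0$ and rational probability distributions $\Lambda_S(x_S)$ on labelings of $\mathcal T_S$ such that:*

1. *the root has the bit label $c$ with probability $\varepsilon_Sp^c(x_S)$;*
2. *every closed admissible labeling has positive probability;*
3. *with probability 1, the second-step subtrees of each node with a bit label $c$ are labeled $c$ throughout;*
4. *$\Lambda_S$ has a strict certificate for every $H\in\mathcal H$ with $H\subseteq S$, every $x_T$, and every $s$.*

*Proof.* We use induction on $|S|$. The argument includes the base case, in which the forest is empty. Let $\Pi$ be the distribution that labels the root $\bot$ and labels the subtrees $(r,S')$ independently according to $\Lambda_{S'}(x_{S'})$. We take
$$\Lambda_S=(1-\varepsilon_S)\Pi+\varepsilon_SM$$
for a sufficiently small rational $\varepsilon_S>0$.

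By (2), $M$ can be negative only on closed admissible labelings with root label $\bot$. By induction, $\Pi$ is positive on all of these. Hence, for small $\varepsilon_S$, $\Lambda_S$ is a probability distribution and is positive on them. The other closed admissible labelings are the constant labelings $c$, with $c$ possible for $x_S$. Each has probability at least $\varepsilon_Sp^c(x_S)/2$. This proves part 2. Parts 1 and 3 follow from the definition of $M$ and the induction hypothesis. For part 4, fix $H$, $x_T$, and $s$.

*A certificate for $\Pi$.* Give direct histories zero entries. Any other history $h$ consists of a part played at the root, followed by plays $h_1,\dots,h_k$ of smaller games at distinct children of the root, where $k\ge0$. Indeed, play leaves a child's subtree only when the game at that child ends early, and then it moves to another child. So $h_1,\dots,h_{k-1}$ end early, and $h_k$ does not.

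The labels seen in the part at the root have a probability $\beta$ that depends only on $x_T$. Given the preceding history, $s$ induces a strategy in each smaller game, for which there is a strict certificate by induction. If $k=0$, set $u(h)=\beta$. Otherwise, let the entries of $h$ be those of $h_k$ multiplied by $\beta\,u(h_1)\cdots u(h_{k-1})$.

C1 holds by independence. C2 holds separately for each history preceding the last smaller game, and so holds for the sum. If $h$ is plausible, then so is each $h_i$, and $\beta>0$ by part 2 of the induction hypothesis. Thus this certificate is nonnegative, and *its essential entries are positive for all histories that are not direct*.

*A certificate for $M$.* Suppose first that $h$ is neither plausible nor direct. Then no closed admissible labeling of the forest agrees with $h$, since adding the root label $\bot$ would give a plausible labeling in $E_h$. By (2) and Lemma 4.3(a), $e_w(h)=0$ for every $w$ possible for $x_{S\setminus H}$. So $M(E_h)=0$ for all $x_H$, and we give $h$ zero entries.

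For the remaining $h\in\Omega_\bot$, set $u(h)=M(E_h)$. If both bits are possible for $x_{S\setminus H}$, this is independent of $x_H$ by Lemma 4.3(a) and (b). If only $w$ is possible, it equals $e_w(h)$, which is also independent of $x_H$.

For the remaining $h\in\Omega_c$, write
$$M(E_h)=\alpha_h\,p^c(x_S)+\gamma_h,\qquad \alpha_h=e_c(h)-e_{1-c}(h),\qquad\gamma_h=e_{1-c}(h).$$
We account for the two terms in turn.

The vector $p^1(\cdot,x_{S\setminus H})$ lies in the relative interior of $F=F(H,x_{S\setminus H})$. It therefore equals $\sum_z\rho(z)v_z$ for a rational probability vector $\rho$ whose support is exactly $\{z:v_z\in F\}$. Start with
$$q(h,z)=\alpha_h\rho(z).$$
These entries satisfy C2. If both bits are possible for $x_{S\setminus H}$, then Lemma 4.3(b) and the fact that $M_0$ and $M_1$ have the same total mass give
$$0=\sum_h\big(e_1(h)-e_0(h)\big)=\sum_{h\in\Omega_1}\alpha_h-\sum_{h\in\Omega_0}\alpha_h ,$$
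where the histories given zero entries above contribute nothing. If only one bit is possible, then $F$ consists of that constant vector alone, and C2 imposes no condition on the support of $\rho$.

Now consider each remaining $h\in\Omega_c$ with $\gamma_h\ne0$. By Lemma 4.3(c), $c\in K_h$ and $h$ is not direct, so $h$ is plausible. Choose rational weights $\lambda(z)$, supported on $\{z:v_z\in F_h\}$, such that $\sum_z\lambda(z)=1$ and $\sum_z\lambda(z)v_z$ is the constant vector $c$. Then, for all $x_H$,
$$\sum_z\lambda(z)f^c(x_H,z)=1,\qquad\sum_z\lambda(z)f^{1-c}(x_H,z)=0.\tag{3}$$
Add $\gamma_h\lambda$ to $q(h,\cdot)$. By (3), this supplies the missing term in C1 for $h$.

If $1-c$ is impossible for $y_h$, then $F_h$ consists of the constant vector $c$ alone, and C2 is unaffected. Otherwise, also add $\gamma_h\lambda$ to $q(h',\cdot)$, where $h'$ is given by Lemma 4.5. This restores C2 and, by (3), does not change the sum in C1 for $h'$.

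We have obtained a certificate for $M$. Since $F\subseteq F_h$ by K1, and $F_h\subseteq F_{h'}$, *every nonzero entry of a history that is not direct is essential*.

A direct history $h\in\Omega_c$ has the entries $R_c(E)\rho(z)\ge0$, where $E$ is as in the proof of Lemma 4.3. If it is plausible, then all labels seen are $c$, and $c$ is possible for $x_{S\setminus H}$. Taking $j=c$ in the definition of $R_c$ shows that $R_c(E)\ge1/2$. Since $F_h=F$, its essential entries are positive.

*Combining the certificates.* Take the two certificates with weights $1-\varepsilon_S$ and $\varepsilon_S$. Every negative entry of the second is matched by a positive entry of the first. So, for small $\varepsilon_S$, the result is a strict certificate for $\Lambda_S$. There are finitely many choices of inputs, $H$, and $s$, so one $\varepsilon_S$ works for all of them. ∎

### 4.4 Representing the game by a protocol

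The protocol consists of at most $\kappa$ *trials*, each implementing $G_N$. The parties maintain a public set $D$ of identified cheaters, initially empty. Members of $D$ take no further part, and their inputs are replaced by fixed defaults.

The *path* of a node $\nu$ is the following sequence of steps: for each proper ancestor $\nu'$, from the root down, the step $r$ at $\nu'$ such that $\nu$ lies in an $r$th-step subtree of $\nu'$; and finally step 3 at $\nu$. The *performers* of a step are the owners of the node at which it takes place. A trial has two phases.

**Setup.** The parties outside $D$ compute the following functionality with identifiable abort. It samples a labeling from $\Lambda_N(x)$, to within statistical distance $2^{-\kappa}$, and identifies the three labels with $\mathbb Z_3$. It splits each label into uniformly random additive shares, one for each pair consisting of a step on the node's path and a performer of that step. Using a fresh key, it signs every share together with the names of its node, step, and holder. Each party receives the verification key, its own signed shares, and those of $D$. If the setup is aborted, the trial ends.

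**Play.** The parties follow $G_N$. In each step, the performers broadcast their signed shares for that step. The shares of $D$ count as having been broadcast. If some performer fails to send validly signed shares, the least such party is deemed to abort. When step 3 at a node is completed, all shares of its label are public. If the label is a bit, the parties output it and halt. If it is $\bot$, or if play ends early, the trial ends.

After each trial, all parties that aborted or were named in the setup are added to $D$. If no trial produces a bit, the parties output 0.

Unlike the game, the protocol lets the adversary abort after seeing a bit $c$ in step 3. By Theorem 4.6(3), every label seen after that is $c$, and the output is still $c$.

**Theorem 4.7.** *If enhanced trapdoor permutations exist, then this protocol computes $f$ with $\mathcal H$-full security.*

*Proof.* Fix $H\in\mathcal H$ and a PPT adversary. By Theorem 2.2 and sequential composition, we may treat each setup as an ideal call. We may also assume that all sampling is exact and, by unforgeability, that the honest parties treat every validly signed share as the true share. These changes have negligible effect. Honest parties never abort, so $D\subseteq T$ throughout.

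Each trial with an abort enlarges $D$, so there are at most $n$ such trials. In each trial, the root label is a bit with probability $\varepsilon_N$, whatever happened earlier. A trial with such a label and no abort ends the protocol. Hence all trials fail with probability at most $\Pr[\mathrm{Bin}(\kappa,\varepsilon_N)\le n]$, which is negligible.

Consider one trial. Let $x_T$ be the inputs that the adversary gives to the setup, with defaults for $D$. Every path starts with a step performed by $N$, so every label has an honest share. For each label, designate one honest share in the last step of its path that has an honest performer.

Let $\omega$ consist of all the other shares, the keys, the signing coins, and the adversary's state and coins. Given the inputs, $\omega$ is independent of the labeling, and its newly chosen parts can be sampled without knowing $x_H$. It determines the adversary's output from the setup, and whether the adversary aborts the setup.

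The designated share of a node $\nu$ is broadcast exactly when $T$ sees the label of $\nu$ in $G_N$. If $\nu$ is not a $T$-node, this happens at step 3 at $\nu$. If it is a $T$-node, it happens at the relevant step of its lowest ancestor that is not a $T$-node. So, given $\omega$, the honest messages are determined by the history of the game, and the adversary's responses define a pure strategy $s_\omega$ in $G_N$. This is the analogue, for coalitions, of condition UG4(c) of [18]. Since $G_N$ has constant size, $s_\omega$ can be computed in polynomial time, by running the adversary on every history.

The simulator samples $\omega$. If the setup is not aborted, it computes $s_\omega$ and uses the certificate for $(H,x_T,s_\omega)$ to sample a terminal history $h$, as described after Definition 4.4. The finitely many certificates are built into the simulator. It then reconstructs the transcript from $\omega$ and $h$.

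If the setup was aborted or the outcome is $\bot$, the trusted party has not been called, and the simulator goes on to the next trial. If the outcome is a bit $c$, the trusted party has been called once and has given $c$ to the honest parties. The simulator then finishes the transcript, using $c$ for all further labels.

In each trial, the joint distribution of the adversary's view and the result is exactly the real one. If all trials fail, the simulator sends default inputs to the trusted party. This happens with negligible probability. ∎

Theorems 3.4 and 4.7 together prove Theorem 3.2.

## 5 Application: Monotone and Random Functions

The characterization lets us establish full security without designing a protocol. Our first application covers, for example, all weighted voting rules.

**Theorem 5.1.** *Suppose that each $X_i$ is totally ordered and that $f:X_N\to\{0,1\}$ is nondecreasing in each input. If enhanced trapdoor permutations exist, then $f$ can be computed with full security against any number of corruptions.*

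*Proof.* Given $H$, $H'$, and $y$, let $a$ be the greatest assignment to $H$ and let $b$ be the least assignment to $H'$. If $f(a,b,y)=0$, then 1 is impossible for $(b,y)$, so $0\in K(H,y)$ by K4. Otherwise 0 is impossible for $(a,y)$, so $1\in K(H',y)$. ∎

Asharov [3] showed that almost all two-party Boolean functions with domains of different sizes are fair. For domains of equal size, the answer turns out to depend on the parity of the number of parties.

We use two published results. First, a uniformly random $k\times k$ sign matrix is singular with probability $O(0.999^k)$ [21]. Equivalently, $m+1$ independent uniform points of $\{0,1\}^m$ are affinely dependent with probability $O(0.999^m)$. By the symmetry of the cube, the same bound holds for the singularity of a random $m\times m$ zero–one matrix. Second, by the upper bound theorem [23], an $m$-dimensional polytope with at most $L$ vertices has at most $2\binom{L}{\lfloor m/2\rfloor}$ facets.

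**Theorem 5.2.** *Assume that enhanced trapdoor permutations exist. Fix $n\ge2$, and choose $f:\{1,\dots,d\}^n\to\{0,1\}$ uniformly at random. With probability tending to 1 as $d\to\infty$:*

*(a) if $n$ is odd, $f$ can be computed with full security against any number of corruptions;*

*(b) if $n$ is even, $f$ cannot be computed with full security against $n/2$ corruptions.*

*Proof.* (a) Let $H$ and $H'$ be disjoint and nonempty with $|H|\le|H'|$, and let $y$ assign the other inputs. It suffices to show that $F(H,y)$ has full dimension $m=d^{|H|}$. Then $K(H,y)=\{0,1\}$, and Definition 3.1 holds for both orders of the pair.

The vectors $v_z$ are $L=d^{n-|H|}$ independent uniform points of $\{0,1\}^m$. If $|H'|>|H|$, at least $m+1$ of the indices $z$ extend $y$. So the face has full dimension except with probability $O(0.999^m)$.

If $|H'|=|H|$, exactly $m$ indices extend $y$, and $L\ge dm$ because $n$ is odd. Except with probability $O(L\cdot0.999^m)$, these $m$ points together with any one of the other points are affinely independent. In that case $P_H$ has full dimension, and $F(H,y)$ is either $P_H$ or a facet containing exactly these $m$ sample points. By symmetry among the $m$-element sets of indices, the latter event has probability at most
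$$2\binom{L}{\lfloor m/2\rfloor}\Big/\binom Lm\le2(d-1)^{-m/2}.$$
There are at most $3^nd^n$ triples $(H,H',y)$, and always $m\ge d$ and $L\le d^n$. A union bound proves (a).

(b) Split $N$ into halves $H$ and $H'$, and view $f$ as a square matrix. With probability tending to 1, the matrices of both $f$ and $1-f$ are nonsingular. The first fact gives $0\notin K(H,y)$ and the second gives $1\notin K(H',y)$, where $y$ is the empty assignment. ∎

## 6 Conclusion

We have characterized the Boolean functions that a fixed number of parties can compute with full security, for every family of corruptible coalitions. The fairness analysis of the protocol takes place entirely in one finite game, where it is exact and needs no computational assumption. Cryptography is used only to implement the dealer and the information sets of that game.

The size of the game and the constant $1/\varepsilon_N$ grow very quickly with $n$, so our construction does not address a number of parties that grows polynomially with the security parameter, as in [11]. The proof also relies on the output being one common bit. It would be interesting to know whether a finite underlying game can yield a multiparty characterization for larger output alphabets, or for functions whose output goes to a single party [2, 17].
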